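\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}

\newtheorem{example}[theorem]{Example}

\def\qed{\hfill $\Box$\medskip}
\def\IC{{\mathbb C}}
\def\IR{{\mathbb R}}
\def\IZ{{\mathbb Z}}
\def\IF{{\mathbb F}}
\def\one{{\bf 1}}

\begin{document}
\openup .8\jot

\title{Growth factors of Hadamard matrices\\
and of matrices with numerical ranges in a sector}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\rho(A)$ be the growth factor of a matrix $A$ in Gaussian elimination.
Cryer conjectured in 1968 that $\rho(K)=n$ for every completely pivoted
Hadamard matrix $K$ of order $n$. For every power of two $n$, we construct
such a matrix with
$$\rho(K)\ge n^{c\log_2 n},$$
where $c>0$ is an absolute constant. Thus the conjecture is false, and
Wilkinson's bound $n^{O(\log n)}$ is optimal up to the constant in the exponent
even for Hadamard matrices. In the other direction, we obtain the optimal bound
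$\rho(A)\le\sec^2(\alpha)$ when the numerical range of $A$ lies in a sector of
half angle $\alpha$ and omits the origin. This gives Cryer's value for Hadamard
matrices of skew type with diagonal pivots, and affirms a conjecture of Zhang on
accretive-dissipative matrices.
\end{abstract}

\begin{AMS}
65F05, 15B34, 15A45, 15A60.
\end{AMS}

\begin{keywords}
Gaussian elimination, growth factor, complete pivoting, Hadamard matrix,
numerical range, accretive-dissipative matrix.
\end{keywords}

\section{Introduction}

Denote by $\|A\|_{\max}$ the largest modulus of an entry of a matrix $A$.
Suppose $A$ is $n\times n$ and has nonzero leading principal minors. After $r$
steps of Gaussian elimination one is left with the Schur complement
$$A^{(r)}=A_{22}-A_{21}A_{11}^{-1}A_{12},\qquad\hbox{where}\quad
A=\begin{pmatrix}A_{11}&A_{12}\cr A_{21}&A_{22}\end{pmatrix}$$
and $A_{11}$ has order $r$; here $A^{(0)}=A$. The upper left entry $p_r(A)$ of
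$A^{(r)}$ is a pivot. It is the ratio of two consecutive leading principal minors.
The numerical stability of the elimination is governed by the growth factor
$$\rho(A)=\max_{0\le r<n}\|A^{(r)}\|_{\max}\big/\|A\|_{\max};$$
see \cite[Chapter 9]{H}. We consider two classes of matrices for which the
largest growth factor has been the subject of conjectures.

Let $W(A)=\{x^*Ax: x^*x=1\}$ be the numerical range of $A$. By a sector of half
angle $\alpha\in[0,\pi/2)$ we mean a rotation about the origin of
$$S_\alpha=\{z\in\IC: |\Im z|\le(\Re z)\tan\alpha\}.$$
When $W(A)$ lies in such a sector, Li and Sze \cite{LS}, extending work of
Drury \cite{D}, proved that
\begin{equation}\label{fischer}
|\det(A)|\le\sec^{2\min\{r,n-r\}}(\alpha)\,|\det(A_{11})\det(A_{22})|.
\end{equation}
Hence a diagonal entry grows by a factor of at most $\sec^2(\alpha)$. The other
entries are not covered by (\ref{fischer}). For an accretive-dissipative matrix
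$A=B+iC$, with $B$ and $C$ positive definite, one has $\sec^2(\alpha)=2$, while
the successive bounds for $\rho(A)$ have been $3\sqrt2$, $4$ and $2\sqrt2$; see
\cite{GIK,Lin,D,Z}. Zhang \cite{Z} proposed the following, and proved it with an
extra factor $\sqrt2$.

\medskip\noindent
{\bf Conjecture 1} \it If $A=B+iC$, where $B$ and $C$ are positive definite with
condition numbers at most $\omega$, then
$$\rho(A)\le 2(1+\omega^2)/(1+\omega)^2.$$
\rm

A Hadamard matrix of order $n$ is a matrix $K$ with entries $\pm1$ and $KK^T=nI$.
Its last pivot is $\pm n$, because $K^{-1}=K^T/n$. If $K$ is of skew type, i.e.,
$K+K^T=2I$, then $W(K)\subseteq S_\alpha$ with $\sec^2(\alpha)=n$, and
(\ref{fischer}) shows that no pivot is larger than the last one. A much older
conjecture asserts that complete pivoting has the same effect on every Hadamard
matrix. Call an invertible matrix $A$ {\it completely pivoted} if
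$|p_r(A)|=\|A^{(r)}\|_{\max}$ for all $r$, so that elimination with complete
pivoting needs no interchanges. Every invertible matrix can be put in this form
by permuting its rows and columns.

\medskip\noindent
{\bf Conjecture 2} (Cryer \cite{Cr}) \it If $K$ is a completely pivoted Hadamard
matrix of order $n$, then $\rho(K)=n$. \rm

\medskip
Conjecture 2 is known for $n\le16$; see \cite{Cr,DP} for small orders, \cite{EM}
for $n=12$, and \cite{KM} for $n=16$. For arbitrary completely pivoted matrices,
Wilkinson \cite{W} showed that
\begin{equation}\label{wilk}
\rho(A)\le n^{1/2}\big(2\cdot3^{1/2}\cdots n^{1/(n-1)}\big)^{1/2}=n^{O(\log n)},
\end{equation}
and the constant in the exponent was reduced in \cite{BEU}. The conjecture that
$\rho(A)\le n$ for all real completely pivoted matrices was refuted in \cite{G,E}.
Recently Shah and Urschel \cite{SU} obtained superpolynomial growth for general
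real matrices. These examples are not Hadamard matrices, and to our knowledge
Conjecture 2 has remained open.

We will disprove Conjecture 2 and affirm Conjecture 1. Our main result,
Theorem \ref{main}, shows together with (\ref{wilk}) that
$$\max\{\rho(K): K\hbox{ is a completely pivoted Hadamard matrix of order }n\}
=n^{\Theta(\log n)}$$
as $n$ runs through the powers of two. There are two parts to the proof.
Theorem \ref{embed} shows that the pivots of any completely pivoted matrix $G$
with entries in $\{0,\pm\frac12,\pm1\}$ occur, up to a common factor, as consecutive
pivots of a completely pivoted Hadamard matrix. The order of the latter is
polynomial in the order of $G$ and in $\|G^{-1}\|$. Lemmas \ref{amplify} and
\ref{digits} supply matrices $G$ that have both very large growth and a
polynomially bounded inverse. The bound for sectors is Theorem \ref{sector}, and
Conjecture 1 is Corollary \ref{corAD}.

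Several ingredients come from earlier work. The complete pivoting order of the
Sylvester matrices is classical; see \cite{DP}. Lemma \ref{amplify} follows the
plan of \cite{SU}, in which a given matrix is repeatedly realized, magnified, as
a Schur complement of a randomized larger one; we give a self-contained version
with the estimates that we need. Reduction to a finite set of entries by binary
expansion, as in Lemma \ref{digits}, was used by Edelman and Urschel \cite{EU}.
The product (\ref{weave}) is a case of Craigen's weaving construction \cite{Cra}.

\section{Results, proofs, and remarks}

All matrices before Theorem \ref{sector} are real. Rows, columns and standard
basis vectors $e_0,e_1,\dots$ are numbered from $0$, and $[a,b)$ denotes an interval
of integers. We write $\one$ for a vector of ones, $x_I$ for the restriction of a
vector $x$ to $I$, and $\|\cdot\|$ for the Euclidean and spectral norms. A sign
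vector has all entries $\pm1$.

We write $A\to S$ if $S=A^{(m)}$ for some $m$ and
$|p_r(A)|=\|A^{(r)}\|_{\max}>0$ for all $r<m$. If $A\to S$ and $S$ is completely
pivoted, then so is $A$, and its last pivots are those of $S$. If $S$ is only
invertible, then $A$ becomes completely pivoted after a permutation of the rows
and columns with indices at least $m$. We will use the formula
\begin{equation}\label{inv}
A^{-1}=\begin{pmatrix}A_{11}^{-1}&0\cr0&0\end{pmatrix}+
\begin{pmatrix}-A_{11}^{-1}A_{12}\cr I\end{pmatrix}S^{-1}
\begin{pmatrix}-A_{21}A_{11}^{-1}&I\end{pmatrix},
\end{equation}
and Hoeffding's inequality for independent uniform signs $\varepsilon_i$:
\begin{equation}\label{hoeff}
{\rm Prob}\Big(\Big|\sum_i\varepsilon_ic_i\Big|>\lambda\Big)
\le2\exp\Big(-\lambda^2\Big/2\sum_ic_i^2\Big).
\end{equation}

For a power of two $m$, let $H_m$ be the Sylvester matrix
$$H_m(u,v)=(-1)^{u\cdot v},\qquad u,v\in[0,m),$$
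where $u\cdot v$ is the inner product of the vectors of binary digits. Then
$H_m=H_m^T$, $H_m^2=mI$, and $H_{hl}=H_h\otimes H_l$. The leading $r\times r$ block
$T_r$ of $H_m$ does not depend on $m\ge r$. A dyadic interval is a set
$[id,(i+1)d)$ with $d$ a power of two. The restriction of a column of $H_m$ to
such an interval is, up to sign, a column of $H_d$.

Let $s(r)$ be the sum of the binary digits of $r$. The binary expansion of $r$
splits $[0,r)$ into $s(r)$ consecutive dyadic intervals of decreasing lengths,
which we call its {\it pieces}. A vector $\kappa\in\IR^r$ is {\it tame} if
$$\|H_{|I|}^{-1}\kappa_I\|_1\le1\qquad\hbox{for every piece $I$ of }[0,r).$$
This inequality says that $\kappa_I$ is a convex combination of columns of
$\pm H_{|I|}$. Hence it passes from $I$ to every dyadic subinterval of $I$.

The first two lemmas show that a leading block $H_m$ can be eliminated under
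complete pivoting whatever the rows below it may be.

\begin{lemma}\label{tame}
The matrix $T_r$ is invertible, and $\det(T_{r+1})/\det(T_r)=(-2)^{s(r)}$.
If $\kappa\in\IR^r$ is tame, then $\|T_r^{-1}\kappa\|_1\le2^{s(r)}-1$.
\end{lemma}

\it Proof. \rm The case $r=0$ is trivial, with $\det(T_0)=1$. Let $d$ be a power
of two, let $0\le r'\le d$, and let $J$ consist of the first $r'$ columns of $I_d$.
Then
$$T_{d+r'}=\begin{pmatrix}H_d&H_dJ\cr J^TH_d&-T_{r'}\end{pmatrix},$$
and the Schur complement of $H_d$ is $-2T_{r'}$. The first two assertions follow by
induction.

Now let $r=d+r'$ with $r'<d$, and split $\kappa$ into $\kappa_0\in\IR^d$ and
$\kappa_1\in\IR^{r'}$. The solution of $T_rw=\kappa$ has the two parts
$$w_0=H_d^{-1}\kappa_0-Jw_1,\qquad w_1=T_{r'}^{-1}(J^T\kappa_0-\kappa_1)/2.$$
Thus, for every $\kappa$,
\begin{equation}\label{rec}
\|T_r^{-1}\kappa\|_1\le\|H_d^{-1}\kappa_0\|_1+
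2\,\big\|T_{r'}^{-1}(J^T\kappa_0-\kappa_1)/2\big\|_1.
\end{equation}
If $\kappa$ is tame, then so are $J^T\kappa_0$ and $\kappa_1$, and hence so is
$(J^T\kappa_0-\kappa_1)/2$. By induction, the right side of (\ref{rec}) is at most
$1+2(2^{s(r')}-1)=2^{s(r)}-1$.
\qed

\begin{lemma}\label{ramp}
Let $m=hl$, where $h\ge2$ and $l$ are powers of two, and let
$$X=\begin{pmatrix}H_m&B\cr C&D\end{pmatrix},\qquad\|X\|_{\max}=1.$$
Suppose each column $\kappa$ of $B$ is of one of the following types.
\begin{itemize}
\item[{\rm (i)}] It agrees with a column of $H_m$ on $[0,m-l)$, and with a possibly
different column of $H_m$ on $[m-l,m)$.
\item[{\rm (ii)}] It equals $c\one+e_{h-1}\otimes\delta$, where $c\in\{0,1\}$,
$e_{h-1}\in\IR^h$, $\delta\in\IR^l$, and $\|\delta\|\le h$.
\end{itemize}
Then $X\to D-CH_m^{-1}B$.
\end{lemma}

\it Proof. \rm Let $r<m$. By Lemma \ref{tame}, $|p_r(X)|=2^{s(r)}$. Every entry of
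$X^{(r)}$ has the form $x-\xi^TT_r^{-1}\kappa_{[0,r)}$, where $|x|\le1$,
$\|\xi\|_\infty\le1$, and $\kappa$ is a column of $H_m$ or of $B$. The columns of
$H_m$ are of type (i). So it suffices to prove for both types that
\begin{equation}\label{l1}
\|T_r^{-1}\kappa_{[0,r)}\|_1\le2^{s(r)}-1.
\end{equation}

A piece of $[0,r)$ does not contain $m-1$, so it is either contained in the dyadic
interval $[m-l,m)$ or disjoint from it. Therefore $\kappa_{[0,r)}$ is tame if
$\kappa$ is of type (i). It is also tame if $\kappa$ is of type (ii) and $r\le m-l$.
In these cases Lemma \ref{tame} gives (\ref{l1}).

Suppose $\kappa$ is of type (ii) and $r=m-l+r'$ with $0<r'<l$. Then
$2^{s(r)}=h2^{s(r')}$. For a dyadic interval $I\subseteq[0,l)$ we have
$\|H_{|I|}^{-1}\delta_I\|_1\le\|\delta_I\|\le h$, so $\delta_{[0,r')}/h$ is tame.
The vector $e_{h-1}\otimes\delta$ vanishes on the first $\log_2h$ pieces of $[0,r)$.
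Applying (\ref{rec}) once for each of these pieces, we get
$$\|T_r^{-1}(e_{h-1}\otimes\delta)_{[0,r)}\|_1\le\|T_{r'}^{-1}\delta_{[0,r')}\|_1
\le h(2^{s(r')}-1)=2^{s(r)}-h.$$
Since $T_r^{-1}\one=e_0$ and $h\ge2$, (\ref{l1}) follows.
\qed

Next we construct matrices with large growth and a small inverse. In each step of
the construction, the elimination of a Sylvester block creates a large multiple of
the identity. The elimination of that block in turn creates a magnified copy of the
preceding matrix.

\begin{lemma}\label{amplify}
For every integer $L\ge7$ there is a completely pivoted matrix $A_L$ of order
$2^{16L}$ with the following properties.
\begin{itemize}
\item[{\rm (a)}] Its entries lie in $[-1,1]\cap2^{-4L^2}\IZ$, and each row has
squared length at most $2^{14L}$.
\item[{\rm (b)}] All its pivots have modulus at least $1$, and one has modulus at
least $2^{L(L-1)/2-21}$.
\item[{\rm (c)}] $\|A_L^{-1}\|\le6^L$.
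\end{itemize}
\end{lemma}

\it Proof. \rm Take $A_7=I$. Suppose $A=A_L$ has been constructed. Put
$$g=4^L,\qquad h=g,\qquad q=g^3,\qquad l=q^2=g^6,\qquad m=hl=g^7,\qquad k=g^8.$$
Thus $A$ has order $k$, and its rows have squared length at most $g^7$.

Let $Q=g^{-4}\Delta H_k$, where $\Delta$ is a diagonal matrix of independent uniform
signs. Then $Q$ is orthogonal. By (\ref{hoeff}), a given entry of $AQ$ has modulus
greater than $1$ with probability at most $2\exp(-g/2)$. As $2g^{16}\exp(-g/2)<1$,
we may fix $\Delta$ so that $\|AQ\|_{\max}\le1$.

We also need a standard family of mutually unbiased Hadamard matrices. Let
$q=2^d$, and use binary digits to identify $[0,l)$ with
$\IF_2^d\times\IF_2^d$. For $a\in\IF_q$, let $M_a$ be the matrix of multiplication
by $a$ in a fixed basis of $\IF_q$ over $\IF_2$. Let $V_a$ be obtained from $H_l$ by
multiplying row $(x,y)$ by $(-1)^{x\cdot M_ay}$. If $a\ne b$, each entry of
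$V_a^TV_b$ has the form
$$\sum_{x,y}(-1)^{x\cdot(M_{a+b}y+u)+v\cdot y}=\pm q,$$
since exactly one $y$ satisfies $M_{a+b}y=u$. Form the $l\times k$ matrix $V$ by
placing $g^2$ distinct matrices $V_a$, $a\ne0$, side by side. Then $VV^T=kI$. The
matrix $V^TV$ has diagonal entries $l$ and other entries in $\{0,\pm q\}$. Because
$V_0=H_l$, the matrix $V^TH_l/q$ has entries $\pm1$.

Define
$$B=g^{-2}e_{h-1}\otimes V,\qquad C=(e_{h-1}^TH_h)\otimes(V^TH_l/q),\qquad
E=g^{-5}V^TV-gI,$$
and
$$X=\begin{pmatrix}H_m&B&0\cr C&E&g^{3/2}Q^T\cr0&AQ&0\end{pmatrix}.$$
The entries of $C$ are $\pm1$, and those of $B$, $E$ and $g^{3/2}Q^T$ have modulus at
most $g^{-2}$. So $\|X\|_{\max}=1$. Each column of $g^{-2}V$ has length $g=h$, so the
columns to the right of $H_m$ are of type (ii) in Lemma \ref{ramp}. Moreover,
$CH_m^{-1}=e_{h-1}^T\otimes V^T/q$, and hence $CH_m^{-1}B=g^{-5}V^TV$. Thus
$$X\to S=\begin{pmatrix}-gI&g^{3/2}Q^T\cr AQ&0\end{pmatrix}.$$

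During the first $k$ steps of the elimination of $S$, the only surviving entries
that change are those in the lower right block. After $r$ steps this block is
$$g^{1/2}A\Delta\Pi_r\Delta,\qquad\hbox{where}\quad
\Pi_r(u,v)=\frac1k\sum_{i<r}H_k(u,i)H_k(v,i).$$
A piece $I$ of $[0,r)$ contributes to each column of $\Pi_r$ a vector with
$k/|I|$ nonzero entries, each of modulus $|I|/k$. So for $r<k$ the columns of
$\Pi_r$ have $1$-norm at most $s(r)\le16L$. The entries of the block are therefore
at most $16Lg^{1/2}\le g$ in modulus, as $L\ge7$. Since $\Pi_k=I$, we obtain
$S\to g^{1/2}A=2^LA$.

It follows that $X$ is completely pivoted with all pivots of modulus at least $1$.
The same is true of $A_{L+1}=X\oplus I$, where the identity brings the order up to
$2^{16(L+1)}$. Its pivots include those of $2^LA$, which gives (b). The entries of
$X$ are multiples of $2^{-4L^2-8L}$, and its rows have squared length at most
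$3g^7$. This gives (a).

For (c), note that
$$S^{-1}=\begin{pmatrix}0&Q^TA^{-1}\cr g^{-3/2}Q&g^{-1/2}A^{-1}\end{pmatrix}.$$
So $\|S^{-1}\|\le2\cdot6^L$, and the first block column of $S^{-1}$ has norm
$g^{-3/2}$. From $\|V\|=g^4$ we get $\|CH_m^{-1}\|=g$ and
$\|H_m^{-1}B\|=g^{-3/2}\le1$. By (\ref{inv}),
$$\|X^{-1}\|\le1+\sqrt2\,\big(g^{-3/2}g+2\cdot6^L\big)\le6^{L+1},$$
as required.
\qed

\begin{lemma}\label{digits}
Let $A$ be a completely pivoted matrix of order $k$ with entries in
$[-1,1]\cap2^{-d}\IZ$, where $d\ge1$. Then there is a matrix $G$ of order $(d+1)k$
with entries in $\{0,\pm\frac12,\pm1\}$ such that $G\to A$ and
$$\|G^{-1}\|\le2+2(1+k\sqrt d)\|A^{-1}\|.$$
\end{lemma}

\it Proof. \rm Put $B_0=A$. For $0\le i<d$, let $D_i$ have the entry $\frac12$ where
$B_i$ is nonnegative and $-\frac12$ elsewhere, and put $B_{i+1}=2(B_i-D_i)$. The
entries of $B_i$ lie in $[-1,1]\cap2^{i-d}\IZ$, so those of $B_d$ lie in
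$\{0,\pm1\}$. Let
$$G=\begin{pmatrix}
I&&&&B_d\cr
-\frac12I&I&&&D_{d-1}\cr
&\ddots&\ddots&&\vdots\cr
&&-\frac12I&I&D_1\cr
&&&-\frac12I&D_0\end{pmatrix}.$$
Each of the first $dk$ elimination steps has pivot $1$. It removes one entry
$-\frac12$ and replaces a row of some $D_i$ by the same row of $B_i$. Thus $G\to A$.
Also,
$$G=\Big(I-\frac12Z\Big)\begin{pmatrix}I&B\cr0&A\end{pmatrix},$$
where $Z$ is the lower block shift and $B$ is the block column with entries
$B_d,\dots,B_1$. The bound follows from $\|(I-\frac12Z)^{-1}\|\le2$ and
$\|B\|\le k\sqrt d$.
\qed

\begin{lemma}\label{complete}
Let $t\ge2$ be a power of two, $z\in\IR^t$ a sign vector, and ${\cal V}$ a set of at
most $t$ vectors in $\IR^t$. There is a Hadamard matrix of order $t$ whose row $0$
is $z^T$ and whose other rows $\xi^T$ satisfy
$$|\xi^Tv|\le4\sqrt{\ln t}\ \|v\|\qquad\hbox{for all }v\in{\cal V}.$$
\end{lemma}

\it Proof. \rm Consider $H_t\Pi\,{\rm diag}(z)$ for a uniformly random permutation
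matrix $\Pi$. Its row $0$ is $z^T$. Any other row of $H_t\Pi$ is uniformly
distributed over the sign vectors with sum zero. Such a vector can be generated by
pairing the coordinates at random, and then independently assigning $(1,-1)$ or
$(-1,1)$ to each pair $(a,b)$. Given the pairing, $\xi^Tv$ is a sum of independent
terms $\pm(z_av_a-z_bv_b)$, whose squares add up to at most $2\|v\|^2$. By
(\ref{hoeff}), each required inequality fails with probability at most $2t^{-4}$.
There are fewer than $t^2$ of them, so some $\Pi$ satisfies them all.
\qed

We can now place a prescribed elimination inside that of a Hadamard matrix.

\begin{theorem}\label{embed}
Let $G$ be a completely pivoted matrix of order $k$ with entries in
$\{0,\pm\frac12,\pm1\}$. Let $N\ge2^{12}$ be a power of two with $k\le N$ and
$\|G^{-1}\|\le N$. Put $m=N^{19}$ and $\gamma=N^3-N^{-1}$. Then there is a
completely pivoted Hadamard matrix $K$ of order $N^{42}$ such that
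$$p_{m+r}(K)=\gamma\,p_r(G),\qquad 0\le r<k.$$
\end{theorem}

\it Proof. \rm Put
$$\sigma=N^4,\qquad l=N\sigma^2=N^9,\qquad h=N^{10},\qquad t=N^{21}.$$
Then $m=hl$ and $\gamma=(\sigma-1)/N$. As $N\ge2^{12}$, we have
$4\sqrt{\ln t}\le\sqrt N$.

\medskip
{\it Step 1. Encoding $G$.} Let $f\in\IR^{\sigma^2}$ be a Kronecker power of
$(1,1,1,-1)^T$. Then $H_{\sigma^2}f=\sigma f$ and $\one^Tf=\sigma$. For
$0\le i,j<k$ define vectors in $\IR^l$ by
$$f_j=e_j\otimes f,\qquad\delta_j=e_j\otimes(f-\one),\qquad
\beta_i=-\frac1{N\sigma}\sum_{j<k}G(i,j)H_lf_j,$$
where $e_j\in\IR^N$. Both $\one+\delta_j$ and $H_lf_j/\sigma$ are sign vectors. So the
entries of $\beta_i$ are multiples of $1/(2N)$ lying in $[-1,1]$. Since
$f_i^T\delta_j$ equals $\sigma^2-\sigma$ if $i=j$ and $0$ otherwise,
\begin{equation}\label{encode}
-\beta_i^TH_l^{-1}\delta_j=\gamma\,G(i,j).
\end{equation}

Define $\Phi:\IR^t\to\IR^l$ by
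$$(\Phi\xi)(v)=\frac1h\sum_{w<h}H_h(h-1,w)\,\xi(wl+v),\qquad0\le v<l.$$
The rows of $\Phi$ have length $h^{-1/2}$ and disjoint supports in $[0,m)$. From
$H_m=H_h\otimes H_l$ we get
\begin{equation}\label{Phi}
\xi_{[0,m)}^TH_m^{-1}(e_{h-1}\otimes\delta)=(\Phi\xi)^TH_l^{-1}\delta,
\qquad\delta\in\IR^l.
\end{equation}
An average of $h$ signs can be any multiple of $2/h$ in $[-1,1]$, and $4N$ divides
$h$. Hence there are sign vectors $z_i\in\IR^t$ with
$$\Phi z_i=\beta_i,\qquad z_i(b)=z_i(0)\quad\hbox{for all }b\ge m.$$

\medskip
{\it Step 2. The Hadamard matrix.} Call the indices $a_i=(i+1)m$, $0\le i<k$,
{\it special}, and the other indices in $[0,t)$ {\it ordinary}. We choose Hadamard
matrices $P_a$ and $Q_a$ of order $t$ for each $a\in[0,t)$. For ordinary $a$, let
$P_a=Q_a=H_t$. For special indices we apply Lemma \ref{complete} as follows.
\begin{itemize}
\item Row $0$ of $P_{a_i}$ is $z_i^T$, and every other row $\xi^T$ satisfies
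\begin{equation}\label{Prow}
\|\Phi\xi\|_\infty\le\sqrt{N/h}=l^{-1/2}.
\end{equation}
\item Column $0$ of $Q_{a_j}$ equals $\one+\delta_j$ on $[m-l,m)$ and has all its other
entries equal to $1$. The restriction $\eta$ of any other column to $[m-l,m)$
satisfies
\begin{equation}\label{Qcol}
|\beta_i^TH_l^{-1}\eta|\le\sqrt N,\qquad0\le i<k.
\end{equation}
\end{itemize}
For (\ref{Qcol}) we used $\|H_l^{-1}\beta_i\|\le1$. By changing the signs of columns
other than column $0$, we may assume that $Q_b(0,b')=1$ for all $b,b'$.

Define a matrix of order $t^2=N^{42}$, indexed by pairs, by
\begin{equation}\label{weave}
K\big((a,a'),(b,b')\big)=P_a(a',b)\,Q_b(a,b').
\end{equation}
Rows with different $a$ are orthogonal, as one sees by summing over $b'$. Rows with
the same $a$ and different $a'$ are orthogonal, as one sees by summing over $b$. So
$K$ is a Hadamard matrix.

Order the rows of $K$ so that the first $m$ are
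$$x_u=(0,u)\quad\hbox{for }0\le u<m-l,\qquad x_u=(u,u)\quad\hbox{for }m-l\le u<m,$$
and the next $k$ are $(a_i,0)$, $0\le i<k$. Order the columns so that the first $m$
are $(v,0)$, $0\le v<m$, and the next $k$ are $(a_j,0)$, $0\le j<k$.

\medskip
{\it Step 3. The first $m$ pivots.} For a row $x=(a,a')$, let $\xi_x^T$ be row $a'$
of $P_a$. Indices below $m$ are ordinary, so the first $m$ entries of row $x$ of $K$
are those of $\xi_x$. For a column $y=(b,b')$, let $\bar b\in[0,m)$ be the residue of
$b$ modulo $m$. Then
$$K(x_u,y)=\begin{cases}H_m(u,\bar b)&\hbox{ if }u<m-l,\cr
H_m(u,\bar b)\,Q_b(u,b')&\hbox{ if }m-l\le u<m.\end{cases}$$
In particular, the leading block of $K$ is $H_m$. The first $m$ entries of column $y$
form a vector
$$H_me_{\bar b}+e_{h-1}\otimes\delta_y,\qquad\|\delta_y\|_\infty\le2.$$
Suppose $b$ is ordinary. The entrywise product of two columns of $H_m$ is a column
of $H_m$, so this vector is of type (i) in Lemma \ref{ramp}. Moreover, $\delta_y$ is
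a difference of two columns of $\pm H_l$, so that $\|H_l^{-1}\delta_y\|_1\le2$. If $b$
is special, then $\bar b=0$ and $\|\delta_y\|\le2\sqrt l\le h$, so the vector is of
type (ii). Lemma \ref{ramp} gives $K\to S=K^{(m)}$. By (\ref{Phi}),
\begin{equation}\label{S}
S(x,y)=K(x,y)-\xi_x(\bar b)-\theta(x,y),\qquad
\theta(x,y)=(\Phi\xi_x)^TH_l^{-1}\delta_y.
\end{equation}

If $x=(a_i,0)$ and $y=(a_j,0)$, then $K(x,y)=z_i(a_j)=z_i(0)=\xi_x(\bar b)$. Also
$\Phi\xi_x=\beta_i$ and $\delta_y=\delta_j$. So $S(x,y)=\gamma G(i,j)$ by
(\ref{encode}). Every other entry of $S$ falls under one of four cases.
\begin{enumerate}
\item The index $b$ is ordinary. Then
$|\theta|\le\|\Phi\xi_x\|_\infty\|H_l^{-1}\delta_y\|_1\le2$.
\item The index $a$ is ordinary. Then the first $m$ entries of $\xi_x$ form a column
of $H_h\otimes H_l$, so $\Phi\xi_x$ is zero or a column of $H_l$. Hence
$|\theta|\le\|\delta_y\|_\infty\le2$.
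\item The index $a$ is special and $a'\ne0$. Then $\|\Phi\xi_x\|\le1$ by
(\ref{Prow}), and $\|H_l^{-1}\delta_y\|\le2$. Hence $|\theta|\le2$.
\item We have $x=(a_i,0)$, the index $b$ is special, and $b'\ne0$. Then
$\delta_y=\eta-\one$ with $\eta$ as in (\ref{Qcol}). Since $H_l^{-1}\one=e_0$, we get
$|\theta|\le\sqrt N+1$.
\end{enumerate}
As $\sqrt N+3\le N/4$, it follows from (\ref{S}) that
$$S=\begin{pmatrix}\gamma G&Y\cr X&Z\end{pmatrix},\qquad
\|X\|_{\max},\ \|Y\|_{\max},\ \|Z\|_{\max}\le N/4.$$

\medskip
{\it Step 4. The next $k$ pivots.} Put $X'=X(\gamma G)^{-1}$, $Y'=(\gamma G)^{-1}Y$ and
$Z'=Z-X'Y$. Since $\gamma\ge N^3/2$, the rows of $X'$ and the columns of $Y'$ have
$1$-norm at most
$$k\,(N/4)\,\|G^{-1}\|/\gamma\le1/2.$$
Hence $\|Z'\|_{\max}\le3N/8$. For $0\le r<k$ we have
\begin{equation}\label{follow}
0_r\oplus S^{(r)}=\gamma\begin{pmatrix}I\cr X'\end{pmatrix}
\big(0_r\oplus G^{(r)}\big)\begin{pmatrix}I&Y'\end{pmatrix}+(0_k\oplus Z').
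\end{equation}
Indeed, this holds for $r=0$ by definition. The last summand vanishes in the first
$k$ rows and columns, so each elimination step on the left side amounts to the
corresponding step on the middle factor.

Let $p=|p_r(G)|=\|G^{(r)}\|_{\max}$. By (\ref{inv}), $(G^{(r)})^{-1}$ is a submatrix
of $G^{-1}$. So the columns of $G^{(r)}$ have length at least $1/N$, whence
$p\ge N^{-3/2}$ and $\gamma p\ge N/2$. The upper left $k\times k$ block of
(\ref{follow}) is $\gamma(0_r\oplus G^{(r)})$. The off-diagonal blocks have entries
of modulus at most $\gamma p/2$, and the lower right block has entries of modulus at
most $\gamma p/4+3N/8\le\gamma p$. Therefore
$$p_r(S)=\gamma\,p_r(G)\qquad\hbox{and}\qquad|p_r(S)|=\|S^{(r)}\|_{\max}.$$
Thus $K\to K^{(m+k)}$. A permutation of the remaining rows and columns makes $K$
completely pivoted.
\qed

\begin{theorem}\label{main}
Let $c=2^{-21}$. For every power of two $n$, there is a completely pivoted Hadamard
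matrix $K$ of order $n$ with
$$\rho(K)\ge n^{c\log_2n}.$$
In particular, Conjecture 2 fails for all sufficiently large powers of two, and it
remains false if $\rho(K)=n$ is replaced by any polynomial upper bound.
\end{theorem}

\it Proof. \rm Let $n=2^\nu$. By Lemma \ref{tame} and (\ref{l1}), $H_n$ is completely
pivoted with $\rho(H_n)=n$. This suffices when $\nu\le2^{21}$. Otherwise put
$L=\lfloor\nu/840\rfloor$, so that $L\ge7$.

Apply Lemma \ref{digits} to the matrix $A_L$ of Lemma \ref{amplify}, with $d=4L^2$.
We obtain a completely pivoted matrix $G$ with entries in $\{0,\pm\frac12,\pm1\}$ and
with a pivot of modulus at least $2^{L(L-1)/2-21}$. Its order is
$(4L^2+1)2^{16L}\le2^{20L}$, and
$$\|G^{-1}\|\le8L\,2^{16L}\,6^L\le2^{20L}.$$
Theorem \ref{embed}, with $N=2^{20L}$, gives a completely pivoted Hadamard matrix $K$
of order $2^{840L}$ with
$$\rho(K)\ge2^{60L-1}\,2^{L(L-1)/2-21}\ge2^{(L+1)^2/2}\ge2^{c\nu^2},$$
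because $L+1>\nu/840$ and $2\cdot840^2<2^{21}$.

It remains to increase the order to $n$. If $K$ is a completely pivoted Hadamard
matrix whose order $m\ge2$ is a power of two, then
$$\begin{pmatrix}H_m&H_m\cr K&-K\end{pmatrix}\to-2K$$
by Lemma \ref{ramp}, with $l=1$. The matrix on the left is thus a completely pivoted
Hadamard matrix of order $2m$ with growth factor at least $2\rho(K)$. We apply this
$\nu-840L$ times.
\qed

We turn to complex matrices with numerical ranges in a sector. The argument below is
the one used for C\'ea's lemma in the theory of Galerkin methods. It extends the bound
that (\ref{fischer}) gives for diagonal entries to all entries.

\begin{theorem}\label{sector}
Suppose $W(A)$ lies in a sector of half angle $\alpha\in[0,\pi/2)$ and
$0\notin W(A)$. Let $A=(a_{ij})$ and $A^{(r)}=(a^{(r)}_{ij})_{i,j\ge r}$. Then
$$|a_{ij}^{(r)}|\le\sec^2(\alpha)\,|a_{ii}a_{jj}|^{1/2}.$$
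Consequently, $\rho(A)\le\sec^2(\alpha)$.
\end{theorem}

\it Proof. \rm After a rotation, $W(A)\subseteq S_\alpha\setminus\{0\}$. Then
$R=(A+A^*)/2$ is positive definite, and all principal submatrices of $A$ are
invertible. Write $A=R^{1/2}(I+T)R^{1/2}$, where $T$ is skew-Hermitian and
$\|T\|\le\tan\alpha$. As $\|I+T\|\le\sec\alpha$,
$$|y^*Ax|\le\sec(\alpha)\,\|x\|_R\|y\|_R,\qquad\hbox{where}\quad\|x\|_R^2=x^*Rx.$$
Fix $j\ge r$. Choose $x\in e_j+{\rm span}\{e_0,\dots,e_{r-1}\}$ so that the first $r$
entries of $Ax$ vanish. Then $a_{ij}^{(r)}=e_i^*Ax$ for $i\ge r$, and
$$\|x\|_R^2\le|x^*Ax|=|e_j^*Ax|\le\sec(\alpha)\,\|x\|_R\|e_j\|_R.$$
Hence $|a_{ij}^{(r)}|\le\sec(\alpha)\|e_i\|_R\|x\|_R\le\sec^2(\alpha)\|e_i\|_R\|e_j\|_R$.
Since $\|e_i\|_R^2=\Re a_{ii}\le|a_{ii}|$, the result follows.
\qed

The constant is attained for every $\alpha$.

\begin{example}\rm
Let $0<\varepsilon\le\cos\alpha$ and
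$$A=\begin{pmatrix}\varepsilon^2&-\varepsilon\tan\alpha\cr
\varepsilon\tan\alpha&1\end{pmatrix}.$$
This matrix is congruent to a normal matrix with eigenvalues $1\pm i\tan\alpha$, so
$W(A)\subseteq S_\alpha\setminus\{0\}$. We have $\|A\|_{\max}=1$ and
$A^{(1)}=\sec^2(\alpha)$.

A Hadamard matrix $K$ of skew type is normal with eigenvalues $1\pm i\sqrt{n-1}$.
Theorem \ref{sector} gives $\rho(K)\le n$, and the last pivot gives equality. Thus
$\rho(K)=n$ for every order in which diagonal pivots are taken.
\qed
\end{example}

\begin{corollary}\label{corAD}
Let $A=B+iC$, where $B$ and $C$ are positive definite with condition numbers at most
$\omega$. Then
$$\rho(A)\le\frac{2(1+\omega^2)}{(1+\omega)^2}<2.$$
\end{corollary}

\it Proof. \rm Fix $r$, and let $(\omega-1)/(\omega+1)<\tau<1$. Wielandt's inequality
\cite[Section 7.4]{HJ} states that
$$|x^*By|^2\le\Big(\frac{\omega-1}{\omega+1}\Big)^2(x^*Bx)(y^*By)
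\qquad\hbox{whenever }x^*y=0,$$
and the same holds for $C$. So $B$ and $C$ stay positive definite when their
off-diagonal blocks are divided by $\tau$. Theorem \ref{sector}, with $\alpha=\pi/4$,
therefore applies to
$$\tilde A=\begin{pmatrix}A_{11}&A_{12}/\tau\cr A_{21}/\tau&A_{22}\end{pmatrix},$$
where $A_{11}$ has order $r$. This matrix has the same diagonal as $A$, so
$\|\tilde A^{(r)}\|_{\max}\le2\|A\|_{\max}$. Now
$$A^{(r)}=(1-\tau^2)A_{22}+\tau^2\tilde A^{(r)},$$
and hence $\|A^{(r)}\|_{\max}\le(1+\tau^2)\|A\|_{\max}$. Let $\tau$ decrease to
$(\omega-1)/(\omega+1)$.
\qed

This affirms Conjecture 1. The $2\times2$ examples in \cite{Z} show that the bound is
attained for every $\omega$.

We end with some remarks on Theorem \ref{main}. Ties cannot be avoided in the
elimination of a Hadamard matrix. Our matrices are completely pivoted as they stand,
so in exact arithmetic the stated growth occurs under any rule that makes no
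interchange when the current pivot is already maximal. Dividing by $\sqrt n$ gives
orthogonal matrices with the same growth. We have not optimized $c$, and the orders
of our counterexamples are far beyond the reach of computation. The proof leaves open
the smallest order at which Conjecture 2 fails, and whether it fails for some
ordering of the rows and columns of a Sylvester matrix.

\end{document}
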